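\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\cX}{\mathcal{X}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\dep}{\mathsf{D}}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\ocy}{\omega_{{\rm CY},t}}
\newcommand{\oref}{\omega^{\rm ref}_t}
\newcommand{\Zr}{Z_{\rm reg}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\avg}{avg}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\MA}{MA}
\DeclareMathOperator{\Sk}{Sk}
\DeclareMathOperator{\re}{Re}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
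\newtheorem{rmk}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Generic regularity of polarized degenerations]{Generic regularity of arbitrary polarized Calabi-Yau degenerations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every polarized algebraic degeneration of Calabi-Yau manifolds with essential skeleton of positive dimension, we show that the Ricci-flat K\"ahler metrics are asymptotic on the generic region to a generalized Calabi ansatz. The ansatz is built from a smooth solution of a real Monge-Amp\`ere equation and a Calabi-Yau variety with canonical singularities.
\end{abstract}

\maketitle

\section{Introduction}
This paper concerns the shape of Ricci-flat K\"ahler metrics along a degenerating family of Calabi-Yau manifolds. Let $\cC$ be a smooth algebraic curve with a coordinate $t$ centered at a point $0$. Let $X\to\cC\setminus\{0\}$ be a smooth projective family of connected $n$-folds with $K_X\cong\mathcal{O}_X$, and let $L$ be a relatively ample line bundle. We denote by $\ocy\in c_1(L|_{X_t})$ the Ricci-flat metric given by Yau's theorem \cite{Ya}, and we set
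\[
T=|\log|t||,\qquad \mu_t=\ocy^n/(L^n),\qquad dd^c=\tfrac{i}{\pi}\partial\overline{\partial}.
\]
Let $m$ be the dimension of the essential skeleton $\Sk(X)$. We assume $m\geq 1$, which is the collapsing case. The diameter of $X_t$ is then comparable to $T^{1/2}$ \cite{LT1}, and $\mu_t$ converges to a measure $\mu_0$ on $\Sk(X)$, equal to a multiple $c_\sigma dy$ of Lebesgue measure on each $m$-dimensional face $\sigma$ \cite{BJ}. Y. Li \cite{Li4} proved that the rescaled K\"ahler potentials converge to the non-Archimedean Calabi-Yau potential of Boucksom-Favre-Jonsson \cite{BFJ2}. The restriction of this potential to $\Sk(X)$ will be called $u$. It is convex on each face.

It is much harder to describe the metric tensors. When $m=n$, their behavior on a ``generic region'' of almost full measure is now understood for all families, by the work of Li \cite{Li2,Li5} and Blum-Liu \cite{BL} on the metric SYZ conjecture. For the intermediate limits $0<m<n$, the expected answer is the generalized Calabi ansatz introduced in \cite{Li2}. To our knowledge this has been confirmed only for special families. There are gluing constructions with $m=1$, such as that of Sun-Zhang \cite{SZ}. The result closest to ours is due to Li-Tosatti \cite{LT2}, who proved metric convergence on the generic region for the hypersurfaces
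\begin{equation}\label{hyper}
X_t=\{F_0F_1\cdots F_m+tF=0\}
\end{equation}
in a Fano manifold. They start from three facts which \cite{Li3} provides for \eqref{hyper}: the ansatz has a smooth Calabi-Yau fiber, $u$ is generically a smooth solution of a real Monge-Amp\`ere equation, and the potentials are uniformly close to those of the ansatz.

We remove all restrictions on the family. To write down the ansatz, we construct in Proposition \ref{model} an \emph{adapted model} $\cX'$ of $X$ for almost every point of a face $\sigma$. It comes with the following data, where $U\subset\sigma\subset\R^m$ is a small neighborhood of the point.
\begin{itemize}
\item A stratum $Z$ of the central fiber, which is a projective $(n-m)$-fold with canonical singularities and $K_Z\cong\mathcal{O}_Z$.
\item A logarithm map $x:X_t\to\R^m$. The part of $x^{-1}(U)$ lying near $Z$ is the \emph{tube} $N_t(U)$.
\item $\Q$-line bundles $\cL',D_1,\dots,D_m$ such that for $y\in U$ the class $\alpha_y=c_1(\cL'+\sum_i u_i(y)D_i)|_Z$ is ample. Subscripts on $u$ denote derivatives.
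\end{itemize}
Let $\omega_{Z,y}\in\alpha_y$ be the singular Ricci-flat metric of \cite{EGZ}. Fix a smooth retraction $\mathrm{pr}$ of a neighborhood of $\Zr$ in $\cX'$ onto $\Zr$. For $K\Subset\Zr$, the ansatz on $N_t(U,K):=N_t(U)\cap\mathrm{pr}^{-1}(K)$ is the $2$-form
\begin{equation}\label{ansatz}
\omega_t=T\sum_{i,j=1}^m u_{ij}(x)\,dx_i\wedge d^cx_j+\mathrm{pr}^*\omega_{Z,x}.
\end{equation}

\begin{theorem}\label{main}
Let $(X,L)$ be any family as above, with $1\leq m\leq n$. The union of the open $m$-dimensional faces of $\Sk(X)$ contains an open set $\cR$ with $\mu_0(\cR)=1$, on which $u$ is smooth and $D^2u>0$. Every point of $\cR$ has a neighborhood $U\subset\sigma$ and an adapted model such that
\begin{equation}\label{rma}
\det(D^2u(y))\int_Z\alpha_y^{n-m}=\frac{(n-m)!}{n!}(L^n)\,c_\sigma\quad\text{on }U,
\end{equation}
and for every $K\Subset\Zr$,
\begin{equation}\label{conv}
\lim_{t\to0}\|\ocy-\omega_t\|_{C^0(N_t(U,K),\,\ocy)}=0.
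\end{equation}
Given $\delta>0$, there are finitely many pairs $(U,K)$, independent of $t$, such that for all small $t$ the sets $N_t(U,K)$ are disjoint and have total $\mu_t$-measure at least $1-\delta$.
\end{theorem}

\begin{corollary}\label{GH}
Every Gromov-Hausdorff limit of $(X_t,2\pi T^{-1}\ocy)$ along a sequence $t\to0$ contains an open dense subset which is homeomorphic and locally isometric to $(\cR,\sum u_{ij}dy_idy_j)$.
\end{corollary}

\begin{rmk}
The convergence holds with all derivatives in coordinates of unit size for $\ocy$, see Theorem \ref{blowup}. In particular the curvature of $\ocy$ is uniformly bounded on $N_t(U,K)$.
\end{rmk}

\begin{rmk}
Theorem \ref{main} extends \cite[Theorem 1.1]{LT2} from the hypersurfaces \eqref{hyper} to all families. For \eqref{hyper} the regular set is explicit, and the fiber metrics are multiples of one smooth metric. In general we have to allow $Z$ to be singular and the ray of $\alpha_y$ to move. When $m=n$ the fiber $Z$ is a point, and we obtain a new proof of the metric convergence which follows from \cite{Li2,Li5,BL}, without valuatively independent bases. We do not obtain a rate of convergence, and we do not describe the complement of $\cR$ in the Gromov-Hausdorff limit.
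\end{rmk}

The main difficulty is that near a stratum of a given model, the potentials converge to $u(x)$ only in measure. They may be much smaller than $u(x)$ on thin sets, and then Savin's theorem \cite{Sa} and its collapsed version in \cite{LT2} do not apply. In Section \ref{s:model} we use the minimal model program to find a model on which all slopes $q$ near $\nabla u(y_0)$ correspond to ample classes. The potential minus $q\cdot x$ then has Laplacian bounded above on all of $X_t$. In Section \ref{s:unif} we apply the mean value inequalities of the Ricci-flat metric to these functions, trap a tube inside a geodesic ball inside a larger tube, and rule out the thin sets. In Section \ref{s:osc} we bound the oscillation of the potential along the fibers of $x$, including near the singularities of $Z$, and deduce a second order estimate. In Section \ref{s:lim} a sharp gradient bound for $x$ forces every blow-up limit to be a product.

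Several ideas are borrowed. Orthogonality of envelopes is used to discard null sets of the skeleton in \cite{Li5}, and birational geometry enters the maximal case through \cite{BL}. The comparison of potentials with convex functions by Skoda estimates comes from \cite{Li1}. Section \ref{s:osc} combines the local $L^\infty$ arguments of Ko\l odziej \cite{Kolo} and B\l ocki \cite{Bl} with Caffarelli's normalization of sections \cite{Ca}, and then applies the Schwarz lemma as in \cite{To}. The sharp gradient bound is modeled on the one for splitting maps in \cite{CN}, and the final rigidity argument is related to those in \cite{TWY,He}.

\section{Setup}\label{s:setup}
We abbreviate $\omega=\ocy$. The parameter $t$ is always small, and constants $C,c>0$ do not depend on it. A point of $\R^m$ is \emph{irrational} if it lies on no rational affine hyperplane.

\subsection{The family and its skeleton}
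We shrink $\cC$ so that $t$ is a regular function vanishing only at $0$. A \emph{model} is a normal variety, flat and projective over $\cC$, which extends $X$. Ampleness is always relative to $\cC$. A finite base change only rescales $T$. So by \cite{KKMS} we may assume that there is a smooth model $\cX$ with reduced snc central fiber $\cX_0$, on which $L$ extends to an ample $\Q$-line bundle $\cL$.

Let $\Omega=\frac{dt}{t}\wedge\Omega_t$ trivialize $K_X$. Multiplying by a power of $t$, we arrange that its divisor as a section of $K_\cX+\cX_0$ is $\sum a_EE$ with $\min a_E=0$. Then $\Sk(X)$ is the part of the dual complex spanned by the components with $a_E=0$. As a set of valuations it is independent of the model, and it is the dual complex of any dlt model on which $\Omega$ generates the log canonical sheaf \cite{NX}. The measure $\mu_t$ is proportional to $|\Omega_t|^2$, and $T^{-m}\int_{X_t}|\Omega_t|^2$ has a positive limit \cite{BJ}.

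From now on we fix an $m$-dimensional face $\sigma$. It corresponds to a connected component $Y$ of some $E_0\cap\dots\cap E_m$. Its points are the monomial valuations $v_y$ with $v_y(t)=1$, and $y_i=v_y(E_i)$, $1\leq i\leq m$, are coordinates on it. Every other component meeting $Y$ has $a_E\geq1$, so the Poincar\'e residue $\Omega_Y$ is holomorphic on $Y$. Let $\nu$ be the probability measure proportional to $|\Omega_Y|^2$, on any birational model of $Y$.

\subsection{Non-Archimedean potentials}
A nonzero section $S\in H^0(X,lL)$ defines a function $g_S(v)=-v(S)/l$ on the Berkovich space $X^{\rm an}$, where $v(S)$ is computed in a trivialization of $\cL$. By a \emph{psh function} on $X^{\rm an}$ we mean a uniform limit of functions $\max_a g_{S_a}$, where the finitely many $S_a$ have no common zero. Psh functions are continuous, and convex on $\sigma$. They form a convex set which is stable under finite maxima. If $D$ is a vertical divisor on a model and $\cL+D$ is nef, then $v\mapsto v(D)$ is psh. We use the following results of \cite{BFJ1,BFJ2}.
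\begin{itemize}
\item There is a psh function $\phi$ with $\MA(\phi)=(L^n)\mu_0$, unique up to a constant. By definition $u(y)=\phi(v_y)$.
\item For continuous $f$ there is a largest psh function $P(f)\leq f$, and $\MA(P(f))$ is carried by $\{P(f)=f\}$.
\item The operator $\MA$ is the diagonal of a positive multilinear operator of mass $(L^n)$, and $\int_{\{\psi<\psi'\}}\MA(\psi')\leq\int_{\{\psi<\psi'\}}\MA(\psi)$.
\end{itemize}

For functions $\psi_t$ on $X_t$ and $\psi\in C^0(X^{\rm an})$, we write $\psi_t\to\psi$ if $\psi_t(p)\to\psi(v)$ whenever $p\to v$ in the hybrid topology \cite{BJ}. By compactness the $\psi_t$ are then uniformly bounded, and $\psi\geq0$ implies $\inf\psi_t\geq-o(1)$. Let $\theta$ be the curvature form of a smooth metric on $\cL$. Every psh function is the limit of smooth functions $\psi_t$ with $\theta+Tdd^c\psi_t\geq0$, by Fubini-Study approximation and a diagonal argument. Li's convergence theorem \cite[Theorem 1.2]{Li4} states that, with suitable normalizing constants,
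\begin{equation}\label{hybrid}
\omega=\theta+Tdd^c\vp_t,\qquad \vp_t\to\phi.
\end{equation}
If $\cL$ is replaced by another extension $\cL+D$ of $L$, all potentials on $X^{\rm an}$ change by $-v(D)$, and we keep the same notation.

\subsection{Local coordinates}\label{s:coord}
Let $\cX'$ be a model with an extension $\cL'$ of $L$ and vertical $\Q$-Cartier divisors $D_1,\dots,D_m$, such that $\cL'+\sum q_iD_i$ is ample for $q$ near some $q_*\in\R^m$. Choose Fubini-Study metrics at the vertices of a small rational simplex around $q_*$. They determine metrics on $\cL'$ and $D_i$, with curvature forms $\theta$ and $\theta^i$. Put $\theta_q=\theta+\sum q_i\theta^i$ and $\theta_*=\theta_{q_*}$. For a closed ball $Q$ around $q_*$ we have
\begin{equation}\label{pos}
\theta_q\geq c\,\theta_*\quad(q\in Q),\qquad \pm\theta^i\leq C\theta_*.
\end{equation}
Let $x_i=-T^{-1}\log|1_{D_i}|$, where $1_{D_i}$ is the canonical section. Then $x_i\to v(D_i)$, so $x:X_t\to\R^m$ is uniformly bounded. For smooth $f$ on $\R^m$,
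\begin{equation}\label{ddc}
\omega_f:=\theta+Tdd^cf(x)=\theta_{\nabla f(x)}+T\sum f_{ij}(x)\,dx_i\wedge d^cx_j.
\end{equation}
Fix $\gamma>0$ small and let $f_*(y)=q_*\cdot y+\gamma|y|^2$. Then $\omega_{f_*}\in c_1(L)$ is uniformly equivalent on $X_t$ to
\[
\oref=\theta_*+T\sum dx_i\wedge d^cx_i .
\]
The function $\phi_*(v)=f_*(v(D_1),\dots,v(D_m))$ is psh, since on the relevant bounded set $f_*$ is a supremum of affine functions with slopes in $Q$.

We need coordinates in two cases. The first is near a general point of $Y\subset\cX$, with $D_i=E_i$ and $q_*=0$. The second is near any point of $\Zr$ in an adapted model. In both cases the model is snc near the point, with components $E'_0,\dots,E'_m$ whose dual simplex $\sigma'$ lies in $\sigma$. Locally $\cX'_0,D_1,\dots,D_m$ is a basis of the lattice spanned by the $E'_i$. On $\sigma'$ we have $v_y(D_i)=y_i$, and passing from $\cL$ to $\cL'$ does not change $u$.

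Choose coordinates $(z'_0,\dots,z'_m,w)$ such that $E'_i=\{z'_i=0\}$ and $t$ is a monomial in $z'$. Let $e^{-\tau_i}$ be the monomial defining $D_i$, and write $\tau=Ts+i\vartheta$. For a ball $B\Subset\mathrm{int}\,\sigma'$, the subset
\[
\{s\in B,\ \vartheta\in(\R/2\pi\mathbb{Z})^m,\ |w|<1\}\subset X_t
\]
will be called a \emph{box} over $B$. On a box we have $z'=O(e^{-cT})$, and $Tx-\re\tau$ is the restriction of a smooth map on the model. Hence $\oref$ is uniformly equivalent to the Euclidean metric in the coordinates $(T^{-1/2}\tau,w)$. By \cite{BJ},
\begin{equation}\label{meas}
\mu_t=(c_\sigma+o(1))\,ds\,\frac{d\vartheta}{(2\pi)^m}\,d\nu(w).
\end{equation}
If $\psi$ is psh and $\psi_t\to\psi$, then
\begin{equation}\label{L1box}
\psi_t-\psi(v_s)\to0\quad\text{in }L^1\text{ of the box}.
\end{equation}
By uniform approximation it suffices to check this for $\psi_t=\max_a(lT)^{-1}\log|S_a|$. In that case it follows from bounded convergence, because for irrational $s$ and general $w$ a single monomial dominates the expansion of each $S_a$.

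Let $\Phi$ be the sum of $T\vp_t$ and a fixed local potential of $\theta$, so that $\omega=dd^c\Phi$. Set $H_t=(4T\Phi_{\tau_i\bar\tau_j})$. The average of $H_t$ over $(\vartheta,w)$ is the Hessian in $s$ of the average of $T^{-1}\Phi$. Therefore
\begin{equation}\label{hess}
\avg_{\vartheta,w}H_t\to D^2u\ \text{ weakly as measures},\qquad \int_{\rm box}\Delta_w\Phi\,d\mu_t\leq C.
\end{equation}
The first assertion follows from \eqref{L1box}, and the second from $\int_{X_t}\omega\wedge\omega_{f_*}^{n-1}=(L^n)$.

\subsection{Riemannian estimates}
Let $g_t$ be the metric with K\"ahler form $2\pi T^{-1}\omega$, and let $\bB(p,r)$ be its balls. Its Laplacian and gradient satisfy
\[
\Delta h=T\tr_\omega dd^ch,\qquad |\nabla h|^2=T\tr_\omega(dh\wedge d^ch).
\]
By \eqref{pos}, on all of $X_t$ we have
\begin{equation}\label{super}
\Delta(\vp_t-q\cdot x)=n-\tr_\omega\theta_q\leq n\qquad(q\in Q).
\end{equation}
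The metrics $g_t$ are Ricci-flat and have bounded diameter \cite{LT1}. The following standard estimates thus hold uniformly in $t$; see \cite{PL,BGL}, and \cite{Ji} for (R4). Averages are taken with respect to $\mu_t$.
\begin{enumerate}
\item[(R1)] For $\ve\leq1$, $\mu_t(\bB(p,\ve r))\geq\ve^{2n}\mu_t(\bB(p,r))$ and $\mu_t(\bB(p,\ve))\geq c\ve^{2n}$.
\item[(R2)] If $h\geq0$ and $\Delta h\geq-n$ weakly, then $h(p)\leq C(\avg_{\bB(p,r)}h+r^2)$.
\item[(R3)] If $h\geq0$ and $\Delta h\leq n$ on $X_t$, then $\avg_{\bB(p,r)}h\leq C(h(p)+r^2)$.
\item[(R4)] $|\nabla h|(p)\leq C\sup_{\bB(p,r)}(r^{-1}|h|+r|\Delta h|)$.
\item[(R5)] The heat semigroup satisfies $|\nabla P_\ve h|^2\leq P_\ve|\nabla h|^2$ and $\|\nabla P_\ve h\|_\infty\leq\ve^{-1/2}\|h\|_\infty$. For fixed $\ve$, its kernel with respect to $\mu_t$ is uniformly bounded and uniformly Lipschitz.
\end{enumerate}

\section{Adapted models}\label{s:model}
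We begin with two facts which hold almost everywhere on $\sigma$. Pointwise values of $D^2u$ refer to the Alexandrov Hessian, which is the density of the absolutely continuous part of the distributional Hessian.

\begin{lemma}\label{nondeg}
At almost every $y\in\sigma$, the function $u$ is twice differentiable, $D^2u(y)>0$, and $\nabla u(y)$ is irrational.
\end{lemma}
\begin{proof}
We work in a box of $\cX$. By \eqref{meas} and Fischer's inequality, $\det H_t\cdot\det(\Phi_{w_i\bar w_j})\geq c$. For $\lambda>0$ and a real positive definite matrix $M$ of determinant one, the arithmetic-geometric mean inequality gives
\[
\lambda^{n-m}\tr(MH_t)+\lambda^{-m}\Delta_w\Phi\geq c.
\]
Average over $(\vartheta,w)$, pass to the limit along a sequence using \eqref{hess}, and take absolutely continuous parts. We find an integrable function $b$ such that almost everywhere
\[
\lambda^{n-m}\tr(MD^2u)+\lambda^{-m}b\geq c
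\]
for a countable dense set of $(\lambda,M)$, hence for all of them. If $D^2u(y)$ were degenerate, we could make the left side arbitrarily small by choosing first $\lambda$ and then $M$. So $D^2u>0$ almost everywhere.

Finally, for $a\neq0$ we have $(D^2u)a=0$ at almost every point of a level set of $a\cdot\nabla u$. Thus each such level set is null.
\end{proof}

\begin{lemma}\label{contact}
Let $\phi'$ be psh. For almost every $y\in\sigma$ there are $\delta\in(0,1)$ and a psh function $\psi$ such that $\delta\phi'+(1-\delta)\psi\leq\phi$ on $X^{\rm an}$, with equality at $v_y$.
\end{lemma}
\begin{proof}
Let $\psi=P\big((\phi-\delta\phi')/(1-\delta)\big)$ and $\psi_\delta=\delta\phi'+(1-\delta)\psi\leq\phi$. The set $\Gamma=\{\psi_\delta=\phi\}$ carries $\MA(\psi)$. Apply the comparison principle on $\{\phi<\psi_\delta+\ve\}$ and let $\ve\to0$. This gives
\[
(L^n)\mu_0(\Gamma)\geq\int_\Gamma\MA(\psi_\delta)\geq(1-\delta)^n\int_\Gamma\MA(\psi)=(1-\delta)^n(L^n).
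\]
Now let $\delta\to0$ along a sequence.
\end{proof}

\begin{proposition}\label{model}
For almost every $y_0\in\sigma$ there is a model $\cX'$ with the following properties, where $Z\subset\cX'$ is the center of $v_{y_0}$.
\begin{enumerate}
\item[(i)] The pair $(\cX',\cX'_{0,\rm red})$ is lc, and $\Omega$ generates its log canonical sheaf.
\item[(ii)] Near the generic point of $Z$, the model is isomorphic to an iterated blow-up of strata of $\cX$. There $Z$ is the stratum cut out by components $E'_0,\dots,E'_m$, whose dual simplex $\sigma'\subset\sigma$ has $y_0$ in its interior.
\item[(iii)] There are an extension $\cL'$ of $L$, equal to $\cL$ at the generic point of $Z$, and vertical $\Q$-Cartier divisors $D_i$ with $v_y(D_i)=y_i$ on $\sigma'$, such that $\cL'+\sum q_iD_i$ is ample for all $q$ near $\nabla u(y_0)$.
\item[(iv)] Every lc center which meets $Z$ contains $Z$. Near $Z$, the $E'_i$ are the only components of $\cX'_0$, they are $\Q$-Cartier, and their intersection is $Z$.
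\item[(v)] $Z$ is normal with canonical singularities, $\Omega_Y$ trivializes $K_Z$, and the model is snc at every point of $\Zr$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $y_0$ be an irrational point at which Lemma \ref{nondeg} holds, and at which Lemma \ref{contact} holds for $\phi'=0$. Put $q_0=\nabla u(y_0)$.

\emph{Step 1: sections whose slopes surround $q_0$.} On $\sigma$ each $g_S$ is a finite maximum of rational affine functions, so it is affine near $y_0$. Let $\mathcal{P}$ be the closure of the set of all $\nabla g_S(y_0)$. It is convex, because sections can be multiplied. Subgradients pass to uniform limits, so every psh function has a subgradient at $y_0$ which lies in $\mathcal{P}$.

Applying this to $\sum q_iv(E_i)$ for small $q$, we get $0\in\mathrm{int}\,\mathcal{P}$. Applying it to the function $\psi$ of Lemma \ref{contact}, we get $q_0\in(1-\delta)\mathcal{P}\subset\mathrm{int}\,\mathcal{P}$. Since $q_0$ is irrational, Carath\'eodory's theorem gives sections $S_a\in H^0(X,lL)$, $0\leq a\leq m$, such that $q_0$ is interior to the simplex with vertices $\nabla g_{S_a}(y_0)$.

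By blowing up strata we obtain an snc model $\cX_1$ with a face $\sigma'\subset\sigma$, containing $y_0$ in its interior, on which all the $g_{S_a}$ are affine. Let $Y_1$ be its stratum, and let $lG_a$ be the closure in $\cX_1$ of the zero divisor of $S_a$. The function $v_y(G_a)$ is affine on $\sigma'$ and vanishes at the vertices. So it is zero, which means that $G_a$ does not contain $Y_1$.

Let $H$ be a general effective $\Q$-divisor in the class of an ample extension of $L$ to $\cX_1$. For small rational $\ve>0$ write $(1-\ve)G_a+\ve H\sim_\Q\cL+V_a$ with $V_a$ vertical. After subtracting a multiple of the central fiber, $v_y(V_a)=q^a\cdot y$ on $\sigma'$, where $q^a\to\nabla g_{S_a}(y_0)$ as $\ve\to0$. Fix $\ve$ so that the $q^a$ still surround $q_0$. Interpolating affinely, we obtain for $q$ in their convex hull effective divisors
\[
G(q)\sim_\R\cL'+\sum q_iD_i,
\]
which do not contain $Y_1$. On $\sigma'$ we have $v_y(\cL'-\cL)=0$ and $v_y(D_i)=y_i$. We keep the same letters for pushforwards.

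\emph{Step 2: the minimal model program.} The log canonical divisor of $\cX_1$ is linearly equivalent to the divisor of $\Omega$. This divisor is effective and vertical, and it omits the components through $Y_1$. By \cite[Theorem 1.8]{Bi2}, a log MMP with scaling contracts it. We reach a $\Q$-factorial dlt model $\cX_2$ on which $\Omega$ generates the log canonical sheaf. For small rational $\ve'>0$, the boundary $\Theta=\cX_{2,0,\rm red}-\ve'\cX_{2,0}$ is klt and $K+\Theta\sim_\Q0$.

The divisor $G(q_0)$ is big. By \cite{BCHM}, for small $\ve''>0$ an MMP with scaling for $K+\Theta+\ve''G(q_0)$ ends with a $\Q$-factorial model $\cX_3$ on which $G(q_0)$ is nef. Neither program changes $X$. Both are isomorphisms at the generic point of $Y_1$, since each step only affects the support of an effective divisor which misses that point.

The set of $q$ for which $G(q)$ is nef on $\cX_3$ is a rational polytope \cite[Proposition 3.2]{Bi1}. As $q_0$ is irrational, it is an interior point. Choose a rational simplex around $q_0$ inside this polytope. The divisors at its vertices are nef and big, hence semiample by the basepoint-free theorem. Let $\cX_3\to\cX'$ be the Stein factorization of the product of the associated morphisms. All the $G(q)$ descend to $\cX'$, and they are ample for $q$ in the interior of the simplex. This proves (i).

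To get (ii) and (iii), we check that no contracted curve $\Gamma$ passes through a general point $p$ of the transform of $Y_1$. We have $G_a\cdot\Gamma\geq0$ because $p\notin G_a$. Since $H$ is ample on $\cX_1$, which agrees with $\cX_3$ near $p$, some multiple of $H$ is equivalent to an effective divisor through $p$ not containing $\Gamma$. Thus $H\cdot\Gamma>0$, and so $G(q_0)\cdot\Gamma>0$. By Zariski's main theorem, $\cX_3\to\cX'$ is an isomorphism near $p$.

\emph{Step 3: the stratum.} Let $\pi:\cX''\to\cX'$ be a dlt modification and let $Y''$ be the center of $v_{y_0}$ on it. This valuation has rational rank $m+1$ and residue field $\C(Y)$, and $\dim\Sk(X)=m$. Hence $Y''$ is a minimal stratum, and it maps birationally onto $Z$.

For $z\in Z$, the strata which are minimal among those meeting $\pi^{-1}(z)$ all have the same image \cite[Theorem 4.40]{Kol}. This image must be $Z$, so every lc center through $z$ contains $Z$. Intersections of lc centers are unions of lc centers, and minimal lc centers are normal \cite[Theorem 9.1]{Fu}. Near $Z$, each $E'_i$ is an integral combination of $\cX'_0$ and the $D_j$. Together these facts give (iv) and the normality of $Z$.

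By adjunction, the divisor of $\Omega_Y$ on $Y''$ is minus the different, so it is $\leq0$. On the other hand $\Omega_Y$ has no poles on any normal birational model, since it is holomorphic on the projective manifold $Y$. Hence $\Omega_Y$ trivializes $K_Z$, and $Z$ is canonical.

Finally let $z\in\Zr$. Taking index one covers of the germ $(\cX',z)$, we obtain a finite cover with a single point over $z$, \'etale over the smooth locus, on which the $E'_i$ are Cartier. It is of klt type, hence Cohen-Macaulay. The intersection $\tilde Z$ of these Cartier divisors is then Cohen-Macaulay and reduced, and by adjunction the pullback of $\Omega_Y$ generates its dualizing sheaf. By duality for the finite flat map $\tilde Z\to Z$, this says that the trace form is nondegenerate. So this map is \'etale. It has a single point over $z$, so the cover has degree one. Thus the $E'_i$ are Cartier at $z$ with smooth scheme-theoretic intersection, which proves (v).
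\end{proof}

\section{Potential theory on the tube}\label{s:tube}
Fix an adapted model, and use the notation of Section \ref{s:coord} for it. Fix a ball $U_0\Subset\mathrm{int}\,\sigma'$ with $\partial u(\overline{U_0})\subset\mathrm{int}\,Q$. By Proposition \ref{model} and the upper semicontinuity of $\partial u$, countably many such balls, for various models, cover almost all of $\sigma$.

For $A\Subset\mathrm{int}\,\sigma'$, let $N_t(A)$ be the set of points of $x^{-1}(A)$ in a fixed small neighborhood of $Z$. The local equations of all the $E_i'$ are $O(e^{-cT})$ there. So $N_t(A)$ approaches $Z$ as $t\to0$, and $x:N_t(A)\to A$ is proper. The constructions of this section are made over a ball slightly larger than $U_0$.

Near singular points of $Z$ we replace boxes by branched covers. Given $z\in Z$, choose $N$ and local equations $z_i$ of the Cartier divisors $ND_i$, and put $\tau_i=-N^{-1}\log z_i$. Suitable monomials $z'_i$ in $t^N,z_1,\dots,z_m$ are local equations of $NE'_i$. Choose regular functions $w=(w_1,\dots,w_{n-m})$ such that $w|_Z$ has an isolated zero at $z$. By Proposition \ref{model}(iv), the map $(z',w)$ is finite near $z$. After rescaling $w$, we obtain a branched cover of bounded degree
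\[
\Pi_t=(\tau,w),
\]
from an open subset of $X_t$ onto $\{\re\tau\in TU_0,\ |w|<3\}$, where $\mathrm{Im}\,\tau$ is taken modulo $2\pi/N$. As before, $Tx-\re\tau$ is smooth on the model. Over a small $w$-ball where $Z$ is smooth and $w|_Z$ is unramified, $\Pi_t$ is an unramified covering by boxes.

We fix finitely many such charts whose subsets $\{|w|<1\}$ cover $Z$. A \emph{cell} is a subset $\{|\re\tau-Ty|\leq1,\ |w|<2\}$ of the target of a chart, with $y\in U_0$. We write $dV$ for Lebesgue measure.

Note that if $B\Subset B'\subset U_0$ are balls, then
\begin{equation}\label{connected}
\text{any two points of $N_t(B)$ are joined by a path in $N_t(B')$.}
\end{equation}
Indeed, by lifting a path in the $w$-variable we can move any point into a box, and $\Zr$ is connected.

\begin{lemma}\label{Lp}
Write $(\Pi_t)_*\mu_t=T^{-m}J\,dV$. There is $\ve>0$ such that $\int J^{1+\ve}dV\leq C$ on every cell.
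\end{lemma}
\begin{proof}
Define $j$ by $\frac{dt}{t}\wedge d\tau_1\wedge\dots\wedge d\tau_m\wedge dw=j\,\Omega$. It is regular near $z$ by Proposition \ref{model}(i), and it does not vanish identically on $Z$. Since $J\leq C\sum_{\Pi_t^{-1}}|j|^{-2}$, it suffices to bound $\int|j|^{-2\ve}|\Omega_t|^2$ over the preimage of a cell.

Take a log resolution of $(\cX',\cX'_0+\mathrm{div}\,j)$ near $z$, which is an isomorphism over the open set where the model is snc and $j\neq0$. Every lc center through $z$ meets this set, so all exceptional divisors have positive log discrepancy. Consider a coordinate polydisc $(\xi_0,\dots,\xi_n)$ of the resolution, in which these divisors are coordinate hyperplanes and $t$ is a monomial. Let $I$ be the set of $k$ such that $\{\xi_k=0\}$ is the strict transform of some $E'_i$. Choose $k_0$ such that $\xi_{k_0}$ divides $t$, with $k_0\in I$ if $I\neq\emptyset$. For small $\ve$ we have on $X_t$
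\[
|j|^{-2\ve}|\Omega_t|^2\leq C\prod_{k\notin I}|\xi_k|\ \prod_{k\neq k_0}i\,d\log\xi_k\wedge d\log\bar\xi_k.
\]
Over a cell, each $\log|z'_i|$ lies in an interval of bounded length. So once the $\xi_k$ with $k\notin I$ are fixed, the same is true of $\log|\xi_k|$ for each $k\in I$. The integral of the right side is therefore bounded.
\end{proof}

The set $w(Z_{\rm sing})$ is a proper analytic subset. So Lemma \ref{Lp} and H\"older's inequality show that for any $\delta>0$,
\begin{equation}\label{tight}
\text{finitely many fixed boxes cover $N_t(U_0)$ up to $\mu_t$-measure $\delta$.}
\end{equation}
Together with \eqref{meas} and \eqref{L1box}, this gives
\begin{equation}\label{L1}
x_*(\mu_t|_{N_t(U_0)})\to c_\sigma dy,\qquad\int_{N_t(U_0)}|\vp_t-u(x)|\,d\mu_t\to0.
\end{equation}

\begin{lemma}\label{skoda}
There are uniformly Lipschitz convex functions $u_t$, converging uniformly to $u$ on $U_0$, and a constant $a>0$, such that the function $\dep=T(u_t(x)-\vp_t)$ satisfies
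\[
\dep\geq-C\ \text{ on }N_t(U_0),\qquad\int\exp\Big(a\max_{\Pi_t^{-1}}\dep\Big)dV\leq C\ \text{ on every cell}.
\]
In each box, $\dep$ is uniformly bounded in $L^1(dV)$ on the sets $\{|\re\tau-Ty|\leq1\}$.
\end{lemma}
\begin{proof}
In each chart, the maximum and the sum (with multiplicities) of $\Phi$ over the fibers of $\Pi_t$ are psh. Let $Tu_t(y)$ be the maximum of $\Phi$ over the sets $\{\re\tau=Ty,\ |w|\leq1\}$ of all our charts. A psh function of $\tau$ which is independent of $\mathrm{Im}\,\tau$ is convex, so $u_t$ is convex. It is uniformly bounded on a larger ball, hence uniformly Lipschitz. This gives $\dep\geq-C$. In particular, for each fixed $R$, the psh function $\Phi-Tu_t(y)$ is bounded above on $\{|\re\tau-Ty|\leq R\}$, in every chart and every box.

Recall that a family of psh functions on a domain, bounded above and bounded below at some point of a fixed compact set, is bounded in $L^1_{\rm loc}$. It then satisfies a uniform local exponential integrability estimate \cite[Theorem 4.4.5]{Ho}.

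Apply this first to $\max_{\Pi_t^{-1}}\Phi-Tu_t(y)$, in the chart where $u_t(y)$ is attained. We find a point in one of finitely many fixed boxes at which $|\re\tau-Ty|\leq C$ and $\Phi-Tu_t(y)\geq-C$. Following chains of overlapping boxes along $\Zr$, we obtain the $L^1$ bound in every box. In any chart, $\sum_{\Pi_t^{-1}}(\Phi-Tu_t(y)-C)$ is now a sum of nonpositive terms, and it is bounded in $L^1$ over a small $w$-ball. Its exponential integrability gives the estimate on cells. Finally, the $L^1$ bound and \eqref{L1box} show that $u_t\to u$.
\end{proof}

\begin{lemma}\label{lip}
Let $h_t$ be uniformly bounded $1$-Lipschitz functions on $(X_t,g_t)$. Every sequence $t\to0$ has a subsequence along which $h_t-h(s)\to0$ in $L^1$ of each box and $h_t-h(x)\to0$ in $L^1(N_t(U_0),\mu_t)$. Here $h\in W^{1,2}(U_0)$ is bounded, and $|\nabla h|^2\leq\tr D^2u$ almost everywhere.
\end{lemma}
\begin{proof}
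In a box, the coordinate vector fields have $g_t$-lengths
\begin{equation}\label{lengths}
|\partial_{s_i}|^2=(H_t)_{ii},\qquad|\partial_{\vartheta_i}|^2=T^{-2}(H_t)_{ii},\qquad|\partial_{w_i}|^2\leq CT^{-1}\Delta_w\Phi.
\end{equation}
By \eqref{hess}, $h_t$ is bounded in $W^{1,2}$ in the variables $(s,\vartheta,w)$, and its derivatives in $\vartheta$ and $w$ tend to zero in $L^2$. So a subsequence converges in $L^2$ to a function $h(s)$. By lower semicontinuity, $|\nabla h|^2ds$ is bounded by the distributional Laplacian of $u$, hence by its absolutely continuous part.

For fixed $(\vartheta,w)$ the map $s\mapsto x$ tends to the identity in $C^1$, so $h(x)-h(s)\to0$ in $L^1$. It follows that overlapping boxes give the same $h$, and we conclude by \eqref{tight}.
\end{proof}

\section{Uniform convergence on the tube}\label{s:unif}
We now upgrade \eqref{L1} to uniform convergence. Call $y_0\in U_0$ \emph{good} if it is a Lebesgue point of $\tr D^2u$, Lemma \ref{nondeg} holds at $y_0$, and Lemma \ref{contact} holds at $y_0$ for $\phi'=\phi_*$. Almost every point is good. We fix one, and allow constants to depend on it. Write $B_r=B_r(y_0)$ and $q_0=\nabla u(y_0)$, and let $\ell_0$ be the affine function tangent to $u$ at $y_0$. Then
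\begin{equation}\label{quad}
c_0|y-y_0|^2\leq u(y)-\ell_0(y)\leq C_0|y-y_0|^2\quad\text{on }U_0.
\end{equation}

\begin{theorem}\label{unif}
For every ball $B_r\subset U_0$ there are $r',\rho>0$ such that, for small $t$, the $\rho$-neighborhood of $N_t(B_{r'})$ in $(X_t,g_t)$ is contained in $N_t(B_r)$, and
\[
\sup_{N_t(B_{r'})}|\vp_t-u(x)|\to0.
\]
\end{theorem}
\begin{proof}
The radius $\rho$ will be small. Constants are independent of $\rho$, and $o(1)$ refers to $t\to0$ with $\rho$ fixed.

\emph{Step 1: a global barrier.} Let $\chi$ be a smooth function of $x$ on $N_t(U_0)$, comparable to $|x-y_0|^2$ and constant near the boundary. Extend it to $X_t$ by that constant. By \eqref{ddc}, $\pm Tdd^c\chi\leq C\oref$. Take $\delta$ and $\psi$ from Lemma \ref{contact}, and smooth $\psi_t\to\psi$ with $\theta+Tdd^c\psi_t\geq0$. For small $c>0$ and suitable $\ve_t\to0$, the function
\[
F_t=\vp_t-\delta f_*(x)-(1-\delta)\psi_t+c\chi+\ve_t
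\]
satisfies
\begin{equation}\label{barrier}
F_t\geq c\chi,\qquad\Delta F_t\leq n\qquad\text{on }X_t.
\end{equation}
The first inequality follows from \eqref{hybrid}. The second holds because $\omega-Tdd^cF_t\geq\delta\omega_{f_*}-cTdd^c\chi\geq0$.

The convex function $\delta\phi_*+(1-\delta)\psi$ touches $u$ from below at $y_0$, so it lies above $\ell_0$ on $U_0$. By \eqref{quad} and \eqref{L1box}, the average of $F_t$ on a fixed box over $B_\rho$ is at most $C\rho^2$ for small $t$.

\emph{Step 2: choice of a center.} We claim that there are a constant $\Lambda$ and points $p_t$ in this box such that $F_t(p_t)\leq C\rho^2$ and
\begin{equation}\label{cluster}
\limsup_{t\to0}\mu_t\big(N_t(B_\rho)\setminus\bB(p_t,\Lambda\rho)\big)\leq\beta(\rho)\rho^m,\qquad\lim_{\rho\to0}\beta(\rho)=0.
\end{equation}

By \eqref{quad}, the distributional Laplacian of $u$ has mass at most $C\rho^m$ on $B_{2\rho}$. By \eqref{hess}, the average of $\tr H_t$ on the box is then at most $C$. Join pairs of points of the box by straight segments in the coordinates $(s,\vartheta,w)$, with $\vartheta\in[0,2\pi]^m$. On a convex domain in $\R^{2n}$, the mean of a nonnegative function along segments, averaged over both endpoints, is at most $2^{2n}$ times its mean on the domain. So by \eqref{lengths} the average length of our segments is at most $C\rho+o(1)$. By Chebyshev's inequality we can choose $p_t$ such that $F_t(p_t)\leq C\rho^2$, and such that $h_t=\dist(p_t,\cdot)$ has average at most $C\rho$ on the box.

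Let $h$ be any limit of $h_t$ given by Lemma \ref{lip}. Its average on $B_\rho$ is at most $C\rho$, and $|\nabla h|\leq C+b$, where $b=|\tr D^2u-\tr D^2u(y_0)|^{1/2}$. The Riesz potential estimate for Sobolev functions gives, for almost every $y\in B_\rho$,
\[
h(y)\leq C\rho+C\int_{B_\rho}\frac{b(y')}{|y-y'|^{m-1}}\,dy'.
\]
The last term has average at most $C\rho\avg_{B_\rho}b$ on $B_\rho$. So for a large constant $\Lambda$, the set $\{h>\Lambda\rho/2\}\cap B_\rho$ has measure at most $C\rho^m\avg_{B_\rho}b$. Since $y_0$ is a Lebesgue point, \eqref{cluster} follows.

\emph{Step 3: the ball lies in a tube.} Let $\bB=\bB(p_t,(\Lambda+3)\rho)$. By \eqref{barrier} and (R3), the average of $\chi$ on the doubled ball $2\bB$ is at most $C\rho^2$. For $q\in Q$ put
\[
f_q=\vp_t-u(y_0)-q\cdot(x-y_0).
\]
Its negative part satisfies $\Delta f_q^-\geq-n$ by \eqref{super}, and
\[
f_q^-\leq C\sqrt\chi+|\vp_t-u(x)|\,\mathbf{1}_{N_t(U_0)}\quad\text{on }X_t.
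\]
Hence (R1), (R2) and \eqref{L1} give $f_q\geq-C\rho$ on $\bB$, for all $q\in Q$.

Fix $\ve_0>0$ with $\overline{B_{\ve_0}(q_0)}\subset Q$. At a point of $\bB\cap N_t(U_0)$ with $x\neq y_0$, take $q=q_0+\ve_0\frac{x-y_0}{|x-y_0|}$. Lemma \ref{skoda} gives $\vp_t\leq u(x)+o(1)$, and so
\[
\ve_0|x-y_0|\leq C_0|x-y_0|^2+C\rho+o(1).
\]
For a large constant $C_1$ and small $\rho$, this excludes $|x-y_0|=C_1\rho$. Since $\bB$ is connected, $p_t\in N_t(B_{2\rho})$, and $x$ is proper on the tube, we conclude that
\begin{equation}\label{inside}
\bB\subset N_t(B_{C_1\rho}).
\end{equation}

\emph{Step 4: a smaller tube lies in the ball.} Let $\dist(p,p_t)=(\Lambda+1)\rho$ and $0<\ve<1$. The ball $\bB(p,\ve\rho)$ lies in $\bB\setminus\bB(p_t,\Lambda\rho)$. By \eqref{L1}, \eqref{cluster} and (R1), its measure is at least $c\ve^{2n}\rho^m$. Consider $k=(c_0\rho^2-f_{q_0})^+$, which satisfies $\Delta k\geq-n$. By \eqref{quad} and \eqref{inside},
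\[
k\leq c_0\rho^2\,\mathbf{1}_{N_t(B_\rho)}+|\vp_t-u(x)|\quad\text{on }\bB.
\]
So (R2) and \eqref{cluster} give
\[
k(p)\leq C\big(\ve^{-2n}\beta(\rho)+\ve^2\big)\rho^2+o(1).
\]
Choosing first $\ve$ and then $\rho$ small, we obtain $f_{q_0}\geq c_0\rho^2/2$ at all points at distance $(\Lambda+1)\rho$ from $p_t$.

Define $r'$ by $16C_0r'^2=c_0\rho^2$. On $N_t(B_{2r'})$ we have $f_{q_0}\leq c_0\rho^2/4+o(1)$, so this set contains no point at that distance. For small $\rho$, the set $N_t(B_{r'})$ meets $\bB(p_t,\Lambda\rho)$ by \eqref{cluster}. Now \eqref{connected} gives
\[
N_t(B_{r'})\subset\bB(p_t,(\Lambda+1)\rho).
\]
If $C_1\rho<r$, this and \eqref{inside} prove the first assertion.

\emph{Step 5: the lower bound.} Let $p\in N_t(B_{r'})$, and let $\ell$ be an affine function supporting $u$ at $x(p)$. Its slope is in $Q$. For $\ve<\rho$ we have $(\ell(x)-\vp_t)^+\leq|u(x)-\vp_t|$ on $\bB(p,\ve)$. By (R1), (R2) and \eqref{L1},
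\[
u(x(p))-\vp_t(p)\leq C\ve^{-2n}o(1)+C\ve^2,
\]
uniformly in $p$. Let $t\to0$ and then $\ve\to0$. The opposite bound is in Lemma \ref{skoda}.
\end{proof}

\section{Fiberwise oscillation and the second order estimate}\label{s:osc}
Fix $\ve_1>0$ with $B_{2\ve_1}(q_0)\subset Q$. Choose $r_1$ so small that $B_{2r_1}\Subset U_0$, that $\partial u(\overline{B_{2r_1}})\subset B_{\ve_1}(q_0)$, and that $\vp_t-u(x)\to0$ uniformly on $N_t(B_{2r_1})$. The next result shows that $\vp_t$ is a function of $x$ up to an error $O(T^{-1})$.

\begin{theorem}\label{osc}
There is $0<r_2<r_1$ with the following property. If $\ell$ is an affine function supporting $u_t$ at a point $y\in B_{r_2}$, then
\begin{equation}\label{lower}
T(\vp_t-\ell(x))\geq-C\ \text{ on }N_t(B_{r_1}),\qquad\vp_t-\ell(x)\geq c\ \text{ on }N_t(\partial B_{r_1}).
\end{equation}
In particular $|\vp_t-u_t(x)|\leq C/T$ on $N_t(B_{r_2})$.
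\end{theorem}
\begin{proof}
Let $q=\nabla\ell$ and $k=T(u_t-\ell)\geq0$. By \eqref{quad}, for small $t$ we have $|q-q_0|\leq Cr_2$ and
\begin{equation}\label{kgrow}
T^{-1}k(y')\geq\tfrac{c_0}{2}|y'-y_0|^2-Cr_2^2.
\end{equation}
For $r_2\ll r_1$ this gives the second inequality in \eqref{lower}. It also shows that the convex set $\Sigma=\{k\leq1\}$ lies in $B_{Cr_2}$.

\emph{Step 1: normalization of $\Sigma$.} By John's lemma there is an affine map $A$, with linear part $A_0$, such that
\[
\{|A|\leq1\}\subset\Sigma\subset\{|A|\leq m\}.
\]
Thus $\|A_0^{-1}\|\leq Cr_2$. Since $|\nabla k|\leq2\ve_1T$ on $B_{r_1}$, the set $\Sigma$ contains a ball of radius $(2\ve_1T)^{-1}$, and so $\|A_0\|\leq2m\ve_1T$. Convexity along rays from $y$ gives $k\geq\frac{|A|}{2m}-\frac12$.

We pass to the universal cover in the variable $\tau$, and use the coordinates $(\eta,w)$ with $\eta=T^{-1}A_0\tau$. A fundamental domain of a cell has bounded diameter in these coordinates. By tiling, the integral bounds of Lemmas \ref{Lp} and \ref{skoda} therefore hold on unit balls in $(\eta,w)$ lying over $B_{r_1}$, with respect to $dV(\eta,w)$. Moreover
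\[
T^{-m}dV(\tau,w)=\kappa\,dV(\eta,w),\qquad\kappa=T^m(\det A_0)^{-2}.
\]

We claim that $\kappa\leq C$. In a box, take a unit ball in $(\eta,w)$ on which $|A(s)|\leq1$. There the psh function $\Phi-T\ell(s)=k(s)-\dep+O(1)$ is bounded in $L^1$. Its complex Hessian has determinant at least $c\kappa$ by \eqref{meas}, so its Euclidean Laplacian is at least $c\kappa^{1/n}$. Integrating against a cutoff function proves the claim.

\emph{Step 2: the barrier.} Put $b=\frac{1}{4m}\sqrt{1+|A|^2}$. Then
\[
k-b\geq\max\Big(\frac k2,\frac{|A|}{4m}\Big)-1,\qquad q+T^{-1}\nabla b\in Q.
\]
It suffices to bound from below the function
\[
G=T(\vp_t-\ell(x))-b(x)=k(x)-b(x)-\dep
\]
on $N_t(\overline{B_{r_1}})$. Where $|x-y_0|\geq r_1/2$ we have $G>0$, by \eqref{kgrow} and because $\dep=o(T)$. So we may assume that $G$ attains its minimum at a point $p\in N_t(B_{r_1/2})$. Let $R=1+|A(x(p))|$.

Choose a chart with $|w(p)|<1$. Let $\varrho=|\eta-\eta(p)|^2+|w-w(p)|^2$ and $\mathbb{B}=\{\varrho<1\}$, and let $\Pi:\hat{\mathbb{B}}\to\mathbb{B}$ be the branched cover induced by $\Pi_t$. On $\hat{\mathbb{B}}$ we have $|A(x)-A(x(p))|\leq C$, with $C$ independent of $r_2$. So if $r_2$ is small, $\hat{\mathbb{B}}$ maps into $N_t(B_{r_1})$, by a local biholomorphism. By \eqref{pos} and \eqref{ddc},
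\[
\omega-dd^cG\geq c\,\theta_*+cR^{-3}\sum_i dA_i(x)\wedge d^cA_i(x)\geq2\lambda\,dd^c\varrho,\qquad\lambda=c'R^{-3}<1,
\]
where $A_1,\dots,A_m$ are the components of $A$. For the second inequality we used that $A(x)-\re\eta$ is, up to a constant, a bounded matrix applied to a fixed smooth map on the model. Define
\[
\tilde G=G-G(p)+\lambda(\varrho-1).
\]
Then $\tilde\omega=\omega-dd^c\tilde G$ is K\"ahler, $\tilde G\geq\lambda(\varrho-1)$, and $\tilde G(p)=-\lambda$.

\emph{Step 3: two bounds for the measure of $E=\Pi(\{\tilde G<0\})$.} We have $\Pi_*\omega^n=(L^n)\kappa J\,dV$. By Ko\l odziej's theorem \cite{Kolo}, there is a psh function $\psi\in C^0(\overline{\mathbb{B}})$, vanishing on the boundary, with
\[
(dd^c\psi)^n=\mathbf{1}_E(L^n)\kappa J\,dV,\qquad\|\psi\|_\infty\leq C\|\mathbf{1}_E\kappa J\|_{L^{1+\ve/2}}^{1/n}\leq C|E|^{\ve'}.
\]
Here $\ve'>0$, and we used Lemma \ref{Lp} and $\kappa\leq C$. For $\delta>0$, the open set $O=\{\tilde G<\psi\circ\Pi-\delta\}$ is relatively compact in $\hat{\mathbb{B}}$ and lies over $E$. On it $(dd^c(\psi\circ\Pi))^n\geq\omega^n$. The comparison principle gives
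\[
\int_O\omega^n\geq\int_O\big(\tilde\omega+dd^c(\psi\circ\Pi)\big)^n\geq\int_O\tilde\omega^n+\int_O\omega^n.
\]
So $O$ is empty for every $\delta$. Evaluating at $p$, we get $c'R^{-3}\leq C|E|^{\ve'}$.

On the other hand, on $\{\tilde G<0\}$ we have $G<G(p)+1$, and so $\dep\geq\frac{R}{4m}-G(p)-C$. Lemma \ref{skoda} then gives $|E|\leq C\exp\big(-a(\frac R{4m}-G(p))\big)$. Comparing the two bounds,
\[
-G(p)\leq C+C\log R-\frac{R}{4m}\leq C.
\]
This proves \eqref{lower}. At points with $x=y$ it says that $\dep\leq C$, which together with Lemma \ref{skoda} gives the last assertion.
\end{proof}

\begin{corollary}\label{C2}
There is a ball $U_1=B_{r_3}\Subset B_{r_2}$ such that
\[
\oref\leq C\omega,\qquad|\nabla x|+|\Delta x|\leq C\qquad\text{on }N_t(U_1).
\]
In each box over a smaller ball, $\omega$ is uniformly equivalent to the Euclidean metric in the coordinates $(T^{-1/2}\tau,w)$, and all its derivatives in these coordinates are uniformly bounded.
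\end{corollary}
\begin{proof}
Let $e=\tr_\omega\theta_*$. The form $\theta_*|_{X_t}$ is induced from a fixed metric on a product of projective spaces, so its bisectional curvature is uniformly bounded above. The Chern-Lu inequality gives $\Delta\log e\geq-CTe$. Let $\ell$ be as in Theorem \ref{osc}. By \eqref{pos} and \eqref{super}, for every sufficiently large constant $M$ the function $\Xi=\log e-MT(\vp_t-\ell(x))$ satisfies
\[
T^{-1}\Delta\Xi\geq e-Mn.
\]
Since $\vp_t-\ell(x)$ is bounded, the maximum principle on $X_t$ gives $\log e\leq CT$. By \eqref{lower}, we can then increase $M$ so that $\Xi\leq0$ on $N_t(\partial B_{r_1})$. At an interior maximum of $\Xi$ we have $e\leq Mn$, and hence $\Xi\leq C$, again by \eqref{lower}. So $\Xi\leq C$ on $N_t(B_{r_1})$. Where $x=y$ we have $T(\vp_t-\ell(x))\leq C$. As $y\in B_{r_2}$ is arbitrary, we get $e\leq C$ on $N_t(B_{r_2})$.

It follows that $|\Delta x_i|=|\tr_\omega\theta^i|\leq C$ there. Theorem \ref{unif} and (R4) give $|\nabla x|\leq C$ on a smaller tube, and thus $\tr_\omega\oref\leq C$. In a box the volume forms of $\omega$ and $\oref$ are comparable, so the two metrics are equivalent. The bounds on derivatives follow from the standard local estimates for a Ricci-flat K\"ahler metric which is uniformly equivalent to the Euclidean one, applied in a slightly larger box.
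\end{proof}

\section{Convergence on the generic region}\label{s:lim}
It remains to identify the limit. Let $W(q)=\int_{\Zr}\theta_q^{n-m}$. This is an intersection number on $Z$, polynomial in $q$ and positive on $Q$.

\begin{lemma}\label{eqn}
On $U_1$ the function $u$ is smooth, $D^2u>0$, and \eqref{rma} holds. If $(u^{ij})=(D^2u)^{-1}$, then for every $\chi\in C^0_c(U_1)$,
\begin{equation}\label{weakgrad}
\int_{N_t(U_1)}\chi(x)\big(\langle\nabla x_i,\nabla x_j\rangle-u^{ij}(x)\big)\,d\mu_t\to0.
\end{equation}
\end{lemma}
\begin{proof}
By Corollary \ref{C2} and \eqref{hess}, $u$ is $C^{1,1}$ with $C^{-1}\leq D^2u\leq C$. Let $f$ be smooth and $\chi\in C^\infty_c(U_1)$. Corollary \ref{C2} and \eqref{ddc} give $\pm\omega_f\leq C(1+\|f\|_{C^2})\omega$ and $\pm Tdd^c\chi(x)\leq C\omega$ on the tube. So all the measures below are bounded by multiples of $\mu_t$, and by \eqref{tight} their limits can be computed in boxes.

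In a box, put $\xi=T^{-1/2}\re\tau$. Then $\omega_f$ differs by $o(1)$ from
\[
\theta_{\nabla f(s)}|_Z+\sum f_{ij}(s)\,d\xi_i\wedge d^c\xi_j,
\]
and $d\xi_i\wedge d^c\xi_i=ds_i\wedge d\vartheta_i/2\pi$. Therefore
\[
\int\chi(x)\,\omega_f^n\to\frac{n!}{(n-m)!}\int\chi\,W(\nabla f)\det(D^2f)\,dy.
\]
By Stokes' theorem,
\[
\int\chi(x)(\omega^n-\omega_f^n)=\int(\vp_t-f(x))\,Tdd^c\chi(x)\wedge\sum_{k=0}^{n-1}\omega^k\wedge\omega_f^{n-1-k}.
\]
The right side is bounded in absolute value by $C\sup|\vp_t-f(x)|$, where $C$ depends on $\chi$ and $\|f\|_{C^2}$. Let $t\to0$, and then let $f$ run through the mollifications of $u$. By \eqref{L1} and dominated convergence, \eqref{rma} holds almost everywhere. So $\det D^2u$ is positive and Lipschitz, and $u$ is smooth by \cite{Ca} and Schauder theory.

We can now take $f=u$. For $a\in\R^m$ let $h=a\cdot x$. Then
\[
|\nabla h|^2\omega^n=nT\big(\tfrac12dd^c(h^2)-h\,dd^ch\big)\wedge\omega^{n-1}.
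\]
Multiply by $\chi(x)$ and integrate. The same integration by parts allows us to replace $\omega^{n-1}$ by $\omega_u^{n-1}$, with an error $o(1)$. In a box, $nT\,dh\wedge d^ch\wedge\omega_u^{n-1}=(\sum u^{ij}a_ia_j+o(1))\,\omega_u^n$. Polarization and approximation of $\chi$ give \eqref{weakgrad}.
\end{proof}

The Ricci curvature turns this averaged statement into a pointwise inequality.

\begin{lemma}\label{sharp}
Suppose that $p_t\in N_t(U_1)$ and $x(p_t)\to y\in U_1$ along a sequence $t\to0$. Then for every $a\in\R^m$,
\[
\limsup|\nabla(a\cdot x)|^2(p_t)\leq\sum u^{ij}(y)a_ia_j.
\]
\end{lemma}
\begin{proof}
Choose $f\in C_c^\infty(U_1)$ with $\nabla f=a$ near $y$. Let $h=f(x)$ and $b=\sum(u^{ij}f_if_j)(x)$, both extended by zero outside the tube. By Corollary \ref{C2}, their gradients and Laplacians are uniformly bounded on $X_t$. Writing $P_\ve h-h=\int_0^\ve P_r\Delta h\,dr$ and using (R5), we get
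\[
|\nabla h|\leq(P_\ve|\nabla h|^2)^{1/2}+C\sqrt\ve,\qquad|P_\ve b-b|\leq C\ve.
\]
Fix $\ve$, and let $\mathcal{K}_t$ be the heat kernel at time $\ve$ based at $p_t$. By (R5) and Lemma \ref{lip}, along a subsequence $\mathcal{K}_t-\mathcal{K}(x)\to0$ in $L^1$ of the tube. The function $\mathcal{K}$ is Lipschitz on $U_1$, since $D^2u$ is bounded there. So \eqref{weakgrad} gives
\[
P_\ve(|\nabla h|^2-b)(p_t)=\int\mathcal{K}_t\,(|\nabla h|^2-b)\,d\mu_t\to0.
\]
Hence $|\nabla h|(p_t)\leq b(p_t)^{1/2}+C\sqrt\ve+o(1)$, and we let $\ve\to0$.
\end{proof}

\begin{theorem}\label{blowup}
Let $y_t\to y\in U_1$ along a sequence $t\to0$. On the universal cover of any box, use the coordinates $\zeta=T^{-1/2}(\tau-Ty_t)$ and $w$, and put $\xi=\re\zeta$. Then
\[
\ocy\longrightarrow\sum u_{ij}(y)\,d\xi_i\wedge d^c\xi_j+\omega_{Z,y}\qquad\text{in }C^\infty_{\rm loc}(\C^m\times\{|w|<1\}).
\]
\end{theorem}
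\begin{proof}
It suffices to identify all subsequential limits. Let $\ell_t$ support $u_t$ at $y_t$. Its slope $q_t$ tends to $q=\nabla u(y)$. Put $\Psi_t=T(\vp_t-\ell_t(x))$, so that $\omega=\theta_{q_t}+dd^c\Psi_t$. By Theorem \ref{osc}, $\Psi_t\geq-C$ on the tube, and $\Psi_t\leq C$ where $x=y_t$. By Corollary \ref{C2} and the Euclidean Harnack inequality, $\Psi_t$ is locally bounded in $(\zeta,w)$, together with all its derivatives.

In these coordinates $\theta_{q_t}\to\theta_q|_Z$ and $T^{1/2}(x-y_t)\to\xi$ smoothly. On the overlap of two boxes, the two coordinates $\zeta$ differ by $O(T^{-1/2})$. So along a subsequence the local limits glue to a smooth function $\Psi$ and a K\"ahler metric
\[
\omega_\infty=\theta_q|_Z+dd^c\Psi\qquad\text{on }\C^m\times\Zr.
\]
By Theorem \ref{osc}, $\Psi(\zeta,\cdot)$ is bounded on $\Zr$ for each $\zeta$. It therefore extends to a bounded $\theta_q$-psh function on a resolution of $Z$. So the restriction $\omega_\zeta$ of $\omega_\infty$ to $\{\zeta\}\times\Zr$ satisfies
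\begin{equation}\label{mass}
\int_{\Zr}\omega_\zeta^{n-m}=W(q).
\end{equation}

Consider the positive Hermitian matrix $\Gamma_{ij}=\tr_{\omega_\infty}(\frac i\pi\partial\xi_i\wedge\bar\partial\xi_j)$. Lemma \ref{sharp} says that $\re\Gamma\leq(D^2u(y))^{-1}$ everywhere. Since $\re\Gamma=\frac12(\Gamma+\overline\Gamma)$ and $\log\det$ is strictly concave,
\begin{equation}\label{det}
\det\Gamma\leq\det\re\Gamma\leq\det(D^2u(y))^{-1},
\end{equation}
with equality throughout only if $\Gamma=(D^2u(y))^{-1}$. Write $d\mathsf{v}=\bigwedge_i d\xi_i\wedge d^c\xi_i$. The Schur complement formula and \eqref{meas} give, respectively,
\[
\omega_\infty^n=\frac{n!}{(n-m)!}\,\frac{d\mathsf{v}\wedge\omega_\zeta^{n-m}}{\det\Gamma},\qquad\omega_\infty^n=(L^n)c_\sigma\,d\mathsf{v}\wedge\nu.
\]
Using \eqref{rma}, we deduce that
\[
\omega_\zeta^{n-m}=\det(D^2u(y))\det\Gamma\cdot W(q)\,\nu.
\]
Since $\nu$ is a probability measure, \eqref{mass} forces equality in \eqref{det} at every point. Thus $\Gamma=(D^2u(y))^{-1}$ and $\omega_\zeta^{n-m}=W(q)\nu$.

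Bounded solutions of the last equation are unique up to a constant \cite{EGZ}. So $\omega_\zeta=\omega_{Z,y}$, and $\Psi$ is the sum of a function on $\Zr$ and a function of $\zeta$. Hence $\omega_\infty$ is a product, and the value of $\Gamma$ determines its first factor.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\cR$ be the union of the balls $U_1$, over all faces, adapted models and good points. It is open and has full measure. Lemma \ref{eqn} gives the assertions about $u$.

Let $U\Subset U_1$. Theorem \ref{blowup} and a diagonal argument show that $\omega_{Z,y}$ depends continuously on $y$, locally uniformly on $\Zr$. In the coordinates of that theorem, $\mathrm{pr}$ converges smoothly to $(\zeta,w)\mapsto w$. So the ansatz \eqref{ansatz} has the same limit as $\ocy$. If \eqref{conv} failed along a sequence of points $p_t$, we would contradict Theorem \ref{blowup} by taking $y_t=x(p_t)$ and passing to a subsequence.

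For the last assertion, Vitali's covering theorem gives finitely many such balls $U$, with disjoint closures and total $\mu_0$-measure greater than $1-\delta/2$. For each of them choose an open set $K\Subset\Zr$ with $\nu(K)>1-\delta/2$. We take $K$ relatively compact in the locus where $\cX'$ agrees with a blow-up of strata of $\cX$. Then $N_t(U,K)$ lies near $Y$, and on it $x$ differs by $O(T^{-1})$ from the logarithm map of $\cX$. So these sets are disjoint for small $t$, and \eqref{meas} gives the bound on their total measure.
\end{proof}

\begin{proof}[Proof of Corollary \ref{GH}]
Let $B\Subset U_1$ be a small ball, and let $\dist_u$ be the distance of the Hessian metric. We claim that, uniformly in $p,p'\in N_t(B)$,
\[
\dist_{g_t}(p,p')=\dist_u(x(p),x(p'))+o(1).
\]
The lower bound follows from Lemma \ref{sharp} and the properness of $x$. For the upper bound, fix $\ve>0$. By (R1) and \eqref{tight}, each point of $N_t(B)$ is within distance $\ve$ of one of finitely many boxes, and moving there changes $x$ by at most $C\ve$. Points of these boxes with the same value of $x$ are at distance $O(T^{-1/2})$, by Corollary \ref{C2}. Within one box, a path with $(\vartheta,w)$ constant has asymptotically the same length as its projection, by Theorem \ref{blowup}. This proves the claim.

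By the end of the previous proof and \eqref{tight}, the tubes of two adapted models over the same ball agree up to measure $o(1)$, and tubes over disjoint closed balls overlap in measure $o(1)$. By Corollary \ref{C2}, the tube over a ball around $y$ contains a geodesic neighborhood of $N_t(\{y\})$ of fixed size. In view of (R1), along a subsequence the map $y\mapsto\lim N_t(\{y\})$ is therefore well defined on $\cR$, injective and open. It is a local isometry by the claim. Its image is dense, because finitely many tubes carry almost all of $\mu_t$, while by (R1) every ball of fixed radius has measure bounded below.
\end{proof}

\end{document}
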